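\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\NN{{\mathcal N}}
\def\LL{{\mathcal L}}
\def\one{{\mathbf 1}}
\def\epsilon{\varepsilon}
\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmU}{Theorem U}
\newtheorem*{thmKO}{Theorem KO}
\numberwithin{equation}{section}

\begin{document}

\title{Trigonometric series with small coefficients\\
converging to zero over cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
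The {\it cubic partial sums} of a series
$\sum\limits_{k\in\Z^d}c(k)e^{ik\cdot x}$ are its sums over the
cubes $[-n,n]^d$. We show that in high dimensions Cantor's uniqueness
theorem fails for these sums even if the coefficients tend to zero.
Namely, for each $d\geq96$ there is a non-zero series with
$c(k)=O(|k|^{(95-d)/2})$ whose cubic partial sums tend to zero at
every point. No such series exists with
$c(k)=O(|k|^{-\epsilon-d/2})$, $\epsilon>0$, so the exponent is
optimal up to an additive constant. For coefficients of polynomial
growth, that is, for Fourier series of distributions, uniqueness
fails in each dimension $d\geq6$.

\bigskip

\noindent{\bf Keywords:} \ Multiple trigonometric series, uniqueness,
cubic partial sums, pseudofunctions

\smallskip

\noindent{\bf MSC:} \ 42B05, 42A63
\end{abstract}

\section{Introduction}

In what follows $\T=\R/2\pi\Z$ and $\N=\{1,2,\dots\}$. For
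$\xi\in\R^d$ we put $|\xi|=\max\limits_\alpha|\xi_\alpha|$, and
distances on $\T^d$ are measured in this norm. The standard basis
vectors are denoted by $e_\alpha$ and the indicator of a set $E$ by
$\one_E$. Fourier coefficients are normalized by
$$
\widehat f(k)=(2\pi)^{-d}\int_{\T^d}f(x)e^{-ik\cdot x}\,dx\ \
\text{for}\ \ k\in\Z^d.
$$
A function $c:\Z^d\to\C$ is the sequence of Fourier coefficients of a
distribution on $\T^d$ precisely when it has at most polynomial
growth. The letter $C$ denotes positive constants, which may change
from line to line.

\begin{definition}\label{d1}\rm The {\it cubic partial sums} of the
trigonometric series with coefficients $c:\Z^d\to\C$ are
$$
S^c_n(x)=\sum_{|k|\leq n}c(k)e^{ik\cdot x}.
$$
The series {\it converges to zero over cubes} if $S_n^c(x)\to0$ for
every $x\in\T^d$. We write $c\in\NN_d$ if $c(0)=1$ and
$\lim\limits_{n\to\infty}n^NS^c_n(x)=0$ for every $x\in\T^d$ and
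every $N\in\N$.
\end{definition}

\begin{remark}\label{r1}\rm A series in $d$ variables can be viewed
as a series in $d+1$ variables which does not depend on the last one.
This maps $\NN_d$ into $\NN_{d+1}$ and preserves any estimate
$c(k)=O(|k|^A)$.
\end{remark}

Cantor proved in 1870 that a trigonometric series in one variable
converging to zero everywhere has zero coefficients. In several
variables the problem depends on the way the series is summed; see
the surveys \cite{aw1,aw3}. For spheres and for unrestricted
rectangles it is solved.

\begin{thmU} Assume that the spherical partial sums of a
trigonometric series on $\T^d$ tend to zero everywhere, or that its
sums over $[-n_1,n_1]\times\dots\times[-n_d,n_d]$ tend to zero
everywhere as $\min n_\alpha\to\infty$. Then all its coefficients
vanish.
\end{thmU}

The spherical case is due to Shapiro \cite{sha} and Cooke \cite{coo}
for $d=2$ and to Bourgain \cite{bou} in general. The rectangular case
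is due to Ash and Welland \cite{awe} for $d=2$ and to Tetunashvili
\cite{tet} and Ash, Freiling and Rinne \cite{afr} in general. For
cubes Ash conjectured that uniqueness fails. The recent papers
\cite{kaz,kp} record this problem as open, with no restriction on the
coefficients.

The proof of Cantor's theorem begins by showing that the coefficients
tend to zero. For cubes this step breaks down: Ash and Wang
\cite{aw2} found everywhere convergent double series whose
coefficients grow at any prescribed subexponential rate. Thus there
are two different questions. One is whether uniqueness can fail at
all. The other is whether it can fail when the coefficients are
assumed to tend to zero. The same distinction occurs for subsequences
of partial sums in one variable. There Kozlov gave an example of
non-uniqueness with large coefficients in 1950, while the case of
small coefficients was settled almost seventy years later by Kozma
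and Olevski\u\i\ \cite{ko}, who also describe the history of that
problem.

\begin{thmKO} There are a non-zero $c\in c_0(\Z)$ and integers
$n_j\to\infty$ such that $S^c_{n_j}(x)\to0$ for every $x\in\T$. This
is impossible if $n_{j+1}=n_j^{1+o(1)}$.
\end{thmKO}

We answer the second question for cubes, and with it the first, in
all sufficiently large dimensions. The main step is to find a
distribution on $\T^3$ with mean $1$ whose cubic partial sums, from
some place on, all vanish on its support. We need this to hold for
each face of the cube separately. For $r\in\N$ and
$\sigma\in\{-1,0,1\}^3$ let
$$
\Gamma_r^\sigma=\{k\in\Z^3:\ k_\alpha=\sigma_\alpha r\ \text{if}\
\sigma_\alpha\neq0,\ \ |k_\alpha|<r\ \text{if}\ \sigma_\alpha=0\}.
$$
For a fixed $r$ these $27$ sets form a partition of
$\{k\in\Z^3:|k|\leq r\}$.

\begin{proposition}\label{p1} There exist a union $Z$ of ten circles
in $\T^3$ and a function $h:\Z^3\to\R$ with $h(0)=1$ and
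$h(k)=O(|k|^{21})$ such that the distribution
$\sum h(k)e^{ik\cdot x}$ is supported on $Z$ and the polynomials
$$
A_r^\sigma(x)=\sum_{k\in\Gamma_r^\sigma}h(k)e^{ik\cdot x}
$$
vanish on $Z$ for all $r\geq20$ and $\sigma\in\{-1,0,1\}^3$.
\end{proposition}

From this distribution we build two series in three variables whose
partial sums are very small on complementary ranges of $n$. Their
tensor product gives the following result.

\begin{theorem}\label{t1} For each $d\geq6$ there exists $c\in\NN_d$
such that $c(k)=O(|k|^{42})$. In particular, the Fourier series of a
non-zero distribution on $\T^6$ can converge to zero over cubes.
\end{theorem}

Each coefficient can then be spread over many frequencies in
additional variables. This leads to our main theorem.

\begin{theorem}\label{t2} For each $d\geq96$ there exists
$c\in\NN_d$ such that
$$
c(k)=O\bigl(|k|^{(95-d)/2}\bigr)\ \ \text{as}\ \ |k|\to\infty.
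$$
In particular, there is a non-zero trigonometric series on $\T^d$
with coefficients tending to zero which converges to zero over cubes.
\end{theorem}

If $c\in\ell_2(\Z^d)$, then $S_n^c$ converges in $L_2(\T^d)$ to the
function with Fourier coefficients $c$, and pointwise convergence to
zero forces $c=0$. Hence the exponent in Theorem~\ref{t2} cannot be
replaced by a number less than $-d/2$. Since
$\sum\limits_{k\neq0}|k|^{-s}<\infty$ for $s>d$, we also get the
following statement.

\begin{corollary}\label{c1} Let $1\leq p<\infty$. Uniqueness for
convergence over cubes holds in all dimensions for series with
coefficients in $\ell_p$ if and only if $p\leq2$. For $p>2$ it fails
whenever $d>95p/(p-2)$.
\end{corollary}

We do not claim that the numbers $6$ and $96$ are optimal, and our
construction gives no information for $2\leq d\leq5$.

\begin{question}\label{q1} What is the least $d$ for which a non-zero
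series with coefficients tending to zero converges to zero over
cubes? What is it for coefficients of polynomial growth?
\end{question}

\section{Proof of Proposition~\ref{p1}}

Let $W$ be the group of the $48$ signed permutation matrices of size
$3$. It acts on $\Z^3$ and on $\T^3$. Put
$$
a=(1,2,3)\ \ \text{and}\ \
V=\{(1,1,1),\,(-1,1,1),\,(1,-1,1),\,(1,1,-1)\}.
$$
Then $0\leq\nu\cdot a\leq6$ for $\nu\in V$, and
$V\cup(-V)=\{-1,1\}^3$. Let $Z$ be the union of the four circles
$\{t\nu:t\in\T\}$ with $\nu\in V$ and the six circles
$\{x\in\T^3:x_\alpha=x_\beta=\tau\}$ with $\alpha<\beta$ and
$\tau\in\{0,\pi\}$.

Denote by $\LL$ the real linear span of the functions on $\Z^3$ of
the form
\begin{equation}\label{span}
p(k)\one_{\{\nu\cdot k=\eta\}}\ \ \ \text{and}\ \ \
p(k)\epsilon^{k_\alpha+k_\beta}\one_{\{k_\gamma=\eta\}},
\end{equation}
where $p$ is a real polynomial of degree at most $21$, $\nu\in V$,
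$\eta\in\Z$, $\epsilon=\pm1$ and $\{\alpha,\beta,\gamma\}=\{1,2,3\}$.
The space $\LL$ is invariant under $W$. For $p=1$ each of the
functions (\ref{span}) is the sequence of Fourier coefficients of a
measure on one of the ten circles, whose density is a multiple of
$e^{i\eta t}$ or of $e^{i\eta x_\gamma}$ respectively. Multiplication
of the coefficients by $p$ amounts to applying a differential
operator. Hence every element of $\LL$ is $O(|k|^{21})$ and is the
sequence of Fourier coefficients of a distribution supported on $Z$.

We need an antisymmetric element of $\LL$ vanishing near the edges of
all large cubes. Let
$$
E=\{k\in\Z^3:\ |k|\geq17\ \ \text{and}\ \ |k_\alpha|\geq|k|-5\ \
\text{for at least two indices $\alpha$}\}.
$$

\begin{lemma}\label{l1} There exists $b\in\LL$ such that $b(a)=1$,
$b=0$ on $E$ and $b(wk)=\det(w)b(k)$ for all $w\in W$ and $k\in\Z^3$.
\end{lemma}

\begin{proof} Let $\delta=\one_{\{a\}}$. For
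$\{\alpha,\beta,\gamma\}=\{1,2,3\}$ consider the tube
$$
T_\gamma=\{k\in\Z^3:|k_\alpha|+|k_\beta|\leq5\}.
$$
Each of the three tubes contains the orbit $Wa$. For $\nu\in V$ put
$$
G_\nu(k)=\one_{\{\nu\cdot k=\nu\cdot a\}}\prod_{\alpha=1}^3
\binom{\nu_\alpha k_\alpha+5}{\nu_\alpha a_\alpha+5},
$$
where $\binom ym=y(y-1)\cdots(y-m+1)/m!$ is treated as a polynomial
in $y$. The product has degree $\nu\cdot a+15\leq21$, so
$G_\nu\in\LL$. We claim that
\begin{equation}\label{tube}
G_\nu=\delta\ \ \text{on}\ \ T_1\cup T_2\cup T_3.
\end{equation}
Clearly $G_\nu(a)=1$. Let $k\in T_\gamma$, $k\neq a$ and
$\nu\cdot k=\nu\cdot a$. The numbers $\nu_\alpha k_\alpha$ and
$\nu_\beta k_\beta$ are at least $-5$, and so is
$\nu_\gamma k_\gamma=\nu\cdot a-\nu_\alpha k_\alpha-\nu_\beta
k_\beta$. Since $\nu\cdot(k-a)=0$ and $k\neq a$, there is an index
$j$ with $\nu_jk_j<\nu_ja_j$. Then $0\leq\nu_jk_j+5<\nu_ja_j+5$ and
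the corresponding binomial coefficient is zero. This proves
(\ref{tube}).

Now fix $\gamma$ and let $\alpha<\beta$ be the other two indices. The
coordinates
$$
u=k_\alpha+k_\beta,\qquad v=k_\alpha-k_\beta,\qquad t=k_\gamma
$$
identify $\Z^3$ with the set of integer triples $(u,v,t)$ such that
$u\equiv v\pmod2$. In these coordinates
$T_\gamma=\{|u|\leq5,\ |v|\leq5\}$. Exactly two vectors $\nu\in V$
satisfy $\nu_\alpha=\nu_\beta$. Let $G^+$ be the sum of the two
corresponding functions $G_\nu$, and let $G^-$ be the sum of the
other two. By (\ref{tube}),
\begin{equation}\label{two}
G^+=G^-=2\delta\ \ \text{on}\ \ T_\gamma.
\end{equation}
For $u\in\Z$ let $I(u)=\{m\in\Z:|m|\leq5,\ m\equiv u\pmod2\}$. This
set has five or six elements. Consider the Lagrange interpolation
operators
\begin{align*}
\Lambda'\phi(u,v,t)&=\sum_{m\in I(u)}\phi(m,v,t)
\prod_{m'\in I(u)\setminus\{m\}}\frac{u-m'}{m-m'},
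\\
\Lambda''\phi(u,v,t)&=\sum_{m\in I(v)}\phi(u,m,t)
\prod_{m'\in I(v)\setminus\{m\}}\frac{v-m'}{m-m'}.
\end{align*}
They commute. Moreover, $\Lambda'\phi=\phi$ where $|u|\leq5$ and
$\Lambda''\phi=\phi$ where $|v|\leq5$. Put
$$
F_\gamma=\Lambda'G^++\Lambda''G^--2\Lambda'\Lambda''\delta.
$$
If $|u|\leq5$, then $\Lambda''G^-(u,v,t)$ involves only the values of
$G^-$ on $T_\gamma$. By (\ref{two}), at such a point
$\Lambda''G^-=2\Lambda''\delta=2\Lambda'\Lambda''\delta$. The same
argument applies with $u$ and $v$ interchanged. Thus
\begin{equation}\label{match}
F_\gamma=G^+\ \ \text{where}\ \ |u|\leq5\ \ \ \text{and}\ \ \
F_\gamma=G^-\ \ \text{where}\ \ |v|\leq5.
\end{equation}
In particular, $F_\gamma=2\delta$ on $T_\gamma$.

Let us check that $F_\gamma\in\LL$. We have
\begin{equation}\label{planes}
\nu\cdot k=\nu_\alpha u+\nu_\gamma t\ \ \text{if}\ \
\nu_\alpha=\nu_\beta\ \ \ \text{and}\ \ \
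\nu\cdot k=\nu_\alpha v+\nu_\gamma t\ \ \text{if}\ \
\nu_\alpha=-\nu_\beta.
\end{equation}
So for fixed $m$ and $t$ the function $v\mapsto G^+(m,v,t)$ is a
polynomial of degree at most $a_\alpha+a_\beta+10\leq15$. If
$|m|\leq5$ and $|t|>11$, this polynomial is zero, since
$0\leq\nu\cdot a\leq6$. The same holds for $u\mapsto G^-(u,m,t)$.
Therefore, once $t$ and the parity of $u$ are fixed, $F_\gamma$ is a
polynomial in $(u,v)$ of degree at most $20$, and
\begin{equation}\label{slab}
F_\gamma(k)=0\ \ \text{if}\ \ |k_\gamma|>11.
\end{equation}
The indicators of the two parity classes are
$(1\pm(-1)^{k_\alpha+k_\beta})/2$. Hence $F_\gamma\in\LL$.

Now let
$$
b_0=\sum_{\nu\in V}G_\nu-F_1-F_2-F_3\in\LL.
$$
Since $Wa$ lies in all three tubes,
\begin{equation}\label{euler}
b_0=(4-3\cdot2)\delta=-2\delta\ \ \text{on}\ \ Wa.
\end{equation}
Next, let $k\in E$. Choose $\alpha<\beta$ so that one of the numbers
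$|k_\alpha|$, $|k_\beta|$ equals $|k|$ and the other is at least
$|k|-5\geq12$. We use the above notation for the remaining index
$\gamma$. By (\ref{slab}), $F_\alpha(k)=F_\beta(k)=0$, and so
$$
b_0(k)=G^+(k)+G^-(k)-F_\gamma(k).
$$
One of the numbers $|u|$, $|v|$ equals
$\bigl||k_\alpha|-|k_\beta|\bigr|\leq5$, and the other equals
$|k_\alpha|+|k_\beta|\geq|t|+12$. If $|u|\leq5$, then $G^-(k)=0$ by
(\ref{planes}) and $F_\gamma(k)=G^+(k)$ by (\ref{match}). If
$|v|\leq5$, then in the same way $G^+(k)=0$ and $F_\gamma(k)=G^-(k)$.
In both cases $b_0(k)=0$.

It remains to put
$$
b(k)=-\frac12\sum_{w\in W}\det(w)\,b_0(wk).
$$
This function has the required symmetry. It belongs to $\LL$ and
vanishes on $E$, because $\LL$ and $E$ are invariant under $W$. The
identity is the only element of $W$ fixing $a$, so (\ref{euler})
gives $b(a)=1$.
\end{proof}

We return to Proposition~\ref{p1}. Take $b$ from Lemma~\ref{l1} and
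put $h(k)=b(k+a)$. Then $h(0)=1$ and $h(k)=O(|k|^{21})$. The
distribution with coefficients $h$ is $e^{-ia\cdot x}$ times the one
with coefficients $b$, so it is supported on $Z$.

The set $\Z^3\setminus E$ is the disjoint union of the cube
$K_0=\{k:|k|\leq16\}$ and the squares
$$
K_{\alpha,m}=\{k:\ k_\alpha=m,\ \ |k_\beta|\leq|m|-6\ \text{for}\
\beta\neq\alpha\},\qquad 1\leq\alpha\leq3,\ \ |m|\geq17.
$$
We call these sets cells. Let us show that
\begin{equation}\label{cell}
\sum_{k\in K}b(k)e^{ik\cdot x}=0\ \ \text{for each cell $K$ and each
$x\in Z$.}
\end{equation}
For any $x\in Z$ and any $\alpha$ there is a reflection $w\in W$ such
that $wx=x$ and $we_\alpha=e_\alpha$. Indeed, if $x=t\nu$ and
$\beta,\gamma$ are the other two indices, take the map replacing
$(x_\beta,x_\gamma)$ by $\nu_\beta\nu_\gamma(x_\gamma,x_\beta)$. If
$x$ lies on one of the other six circles, then $x_\beta\in\{0,\pi\}$
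for some $\beta\neq\alpha$, and we take the change of sign of this
coordinate. Such a reflection maps each of the cells $K_0$ and
$K_{\alpha,m}$ onto itself. The substitution $k\mapsto wk$ preserves
$e^{ik\cdot x}$ and changes the sign of $b(k)$, which gives
(\ref{cell}).

Let $r\geq20$. Then $K_0-a\subseteq\Gamma_r^0$. If
$k\in K_{\alpha,m}-a$, then $k_\alpha=m-a_\alpha$, while for
$\beta\neq\alpha$
$$
|k_\beta|\leq|m|-6+a_\beta<|m|-a_\alpha\leq|m-a_\alpha|,
$$
since $a_\alpha+a_\beta\leq5$. Hence the whole set $K_{\alpha,m}-a$
lies in $\Gamma_r^0$ if $|m-a_\alpha|<r$, lies in one of the two sets
$\Gamma_r^{\pm e_\alpha}$ if $|m-a_\alpha|=r$, and meets none of the
sets $\Gamma_r^\sigma$ if $|m-a_\alpha|>r$. Thus each set
$(a+\Gamma_r^\sigma)\setminus E$ is a union of cells. Since $b=0$ on
$E$, (\ref{cell}) shows that $A_r^\sigma=0$ on $Z$.
Proposition~\ref{p1} is proved.

\section{Proof of Theorem~\ref{t1}}

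By Remark~\ref{r1}, it suffices to treat $d=6$. We repeatedly
multiply by strongly dilated functions of mean $1$ whose partial sums
are small on their supports. This scheme is due to Kozma and
Olevski\u\i\ \cite{ko}. In their construction each factor takes care
of one partial sum. Proposition~\ref{p1} allows each factor to take
care of a very long interval of consecutive partial sums.

We smooth the distribution from Proposition~\ref{p1} by a compactly
supported function with rapidly decreasing Fourier transform. Such
functions are classical in the theory of non-quasi-analytic classes
\cite{ing}; Shkarin \cite{shk} used them to control partial sums of
series with growing coefficients. Let $t_m=\frac13m^{-3/2}$ and
$$
\Psi(\xi)=\prod_{\alpha=1}^3\prod_{m=1}^\infty
\frac{\sin(t_m\xi_\alpha)}{t_m\xi_\alpha}\ \ \text{for}\ \
\xi\in\R^3.
$$
Since $\sum t_m<1$, $\Psi$ is the Fourier transform of a probability
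measure on $[-1,1]^3$. If $|\xi_\alpha|=|\xi|$, then the factors with
this $\alpha$ and $m\leq(|\xi|/6)^{2/3}$ have modulus at most $1/2$.
It follows that
\begin{equation}\label{psi}
|\Psi(\xi)|\leq1,\qquad|1-\Psi(\xi)|\leq3|\xi|,\qquad
|\Psi(\xi)|\leq Ce^{-2\sqrt{|\xi|}}.
\end{equation}
Let $h$ and $Z$ be as in Proposition~\ref{p1}. For $L\geq1$ the
function
$$
H_L(x)=\sum_{l\in\Z^3}h(l)\Psi(l/L)e^{il\cdot x}
$$
is smooth, has mean $1$ and vanishes at all $x$ with
$\text{\rm dist}(x,Z)>1/L$.

For $B\geq1$ and $f\in C(\T^3)$ put
$$
\|f\|_B=\sum_{k\in\Z^3}|\widehat f(k)|\,e^{\sqrt{|k|/B}}.
$$
This quantity does not increase with $B$, and
$\|fg\|_B\leq\|f\|_B\|g\|_B$. By (\ref{psi}), for all $M\in\N$ and
all sufficiently large $L$,
\begin{equation}\label{norm}
\|H_L(M\,\cdot\,)\|_{ML}=\|H_L\|_L\leq
C\sum_{l\in\Z^3}(1+|l|)^{21}e^{-\sqrt{|l|/L}}\leq CL^{24}\leq L^{25}.
\end{equation}

Let
$$
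M_j=3^{j!},\qquad B_j=M_{j+2}^{1/50},\qquad L_j=B_j/M_j.
$$
We have $M_{j+2}=M_{j+1}^{j+2}=M_j^{(j+1)(j+2)}$. So we can fix
$j_0\geq100$ such that for each $j\geq j_0$ the estimate (\ref{norm})
holds with $L=L_j$ and
\begin{equation}\label{par}
L_j\geq M_{j+1}^{j/100},\qquad
M_j^{1/2}\exp\Bigl(-\sqrt{M_j^{49/50}/2}\,\Bigr)\leq M_{j+2}^{-2}.
\end{equation}
Define smooth functions on $\T^3$ by
$$
f_{j_0-2}=f_{j_0-1}=1\ \ \ \text{and}\ \ \
f_j(x)=f_{j-2}(x)\,H_{L_j}(M_jx)\ \ \text{for}\ \ j\geq j_0.
$$
Thus even and odd indices form two separate products. Induction gives
$\|f_j\|_{B_j}\leq B_j^{25}=M_{j+2}^{1/2}$, since by (\ref{norm})
$$
\|f_j\|_{B_j}\leq\|f_{j-2}\|_{B_{j-2}}L_j^{25}\leq
M_j^{1/2}L_j^{25}\leq B_j^{25}.
$$
Together with (\ref{par}) and the equality $B_{j-2}=M_j^{1/50}$, this
yields
\begin{equation}\label{tail}
\sum_{\theta\in\Z^3}|\widehat f_{j-2}(\theta)|\leq M_j^{1/2}\ \ \
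\text{and}\ \ \ \sum_{|\theta|>M_j/2}|\widehat f_{j-2}(\theta)|\leq
M_{j+2}^{-2}\ \ \ \text{for}\ \ j\geq j_0.
\end{equation}

Since $M_j$ is odd, each $k\in\Z^3$ has a unique representation
\begin{equation}\label{rep}
k=\theta+M_jl\ \ \text{with}\ \ \theta,l\in\Z^3,\ \ |\theta|<M_j/2.
\end{equation}
In the sum $\widehat f_j(k)=\sum\limits_{l'}\widehat
f_{j-2}(k-M_jl')\widehat H_{L_j}(l')$ we have $|k-M_jl'|>M_j/2$ for
all $l'\neq l$. Also $|\widehat H_{L_j}(l')|\leq L_j^{25}\leq
M_{j+2}$. Hence (\ref{tail}) implies that
\begin{equation}\label{step}
\bigl|\widehat f_j(k)-\widehat
f_{j-2}(\theta)h(l)\Psi(l/L_j)\bigr|\leq M_{j+2}^{-1}.
\end{equation}
In particular, $|\widehat f_j(k)-\widehat f_{j-2}(k)|\leq
M_{j+2}^{-1}$ if $|k|<M_j/2$. Therefore the limits
$$
g_j(k)=\lim_{m\to\infty}\widehat f_{j+2m}(k)
$$
exist. They depend only on the parity of $j$, so each $g_j$ equals
$g_0$ or $g_1$. If $j\geq j_0$ and $|k|<M_{j+2}/2$, then
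$|g_j(k)-\widehat f_j(k)|\leq\sum\limits_{m\geq2}M_{j+2m}^{-1}\leq
M_{j+2}^{-1}$. By (\ref{step}), in the notation (\ref{rep}),
\begin{equation}\label{coef}
\bigl|g_j(k)-\widehat f_{j-2}(\theta)h(l)\Psi(l/L_j)\bigr|\leq
2M_{j+2}^{-1}\ \ \text{for}\ \ j\geq j_0,\ \ |k|<M_{j+2}/2.
\end{equation}
Taking $k=0$ and $j=j_0,\,j_0+1$, we see that $g_0(0)$ and $g_1(0)$
are non-zero. If $|k|$ is large, there is $j\geq j_0$ of either
prescribed parity with $M_j/2<|k|<M_{j+2}/2$. Then
$1\leq|l|\leq2|k|/M_j$, and (\ref{tail}) and (\ref{coef}) give
$|g_j(k)|\leq1+CM_j^{1/2}(2|k|/M_j)^{21}$. Thus
\begin{equation}\label{growth}
|g_0(k)|+|g_1(k)|\leq C(1+|k|)^{21}\ \ \text{for all}\ \ k\in\Z^3.
\end{equation}

\begin{lemma}\label{l2} There is a constant $C$ such that for each
$x\in\T^3$ and all but finitely many $j\geq j_0$,
$$
|S_n^{g_j}(x)|\leq Cn^{26}L_j^{-1}\ \ \text{whenever}\ \
20M_j\leq n<20M_{j+1}.
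$$
The exceptional values of $j$ depend on $x$.
\end{lemma}

\begin{proof} Fix $x$. For $\sigma\in\{-1,0,1\}^3$ let
$$
Y_\sigma=\{y\in\T^3:\ y_\alpha=x_\alpha\ \text{whenever}\
\sigma_\alpha=0\}.
$$
Call $j$ exceptional if for some $\sigma$ the function $f_j$ vanishes
identically on $Y_\sigma$, while $f_{j-2}$ does not. If $f_j$
vanishes on $Y_\sigma$, then so do $f_{j+2},f_{j+4},\dots$. Hence
each $\sigma$ accounts for at most one exceptional index of each
parity, and there are at most $54$ exceptional indices.

Let $j\geq j_0$ be non-exceptional and let $20M_j\leq n<20M_{j+1}$.
Write $M=M_j$, $L=L_j$, $f=f_{j-2}$ and $n=rM+s$, where $r,s\in\Z$
and $|s|<M/2$. Then $20\leq r\leq n$. For $k=\theta+Ml$ as in
(\ref{rep}), the inequality $|k_\alpha|\leq n$ holds if
$|l_\alpha|<r$ and fails if $|l_\alpha|>r$. If $l_\alpha=\pm r$, it
is equivalent to $\pm\theta_\alpha\leq s$. Thus $|k|\leq n$ exactly
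when $l\in\Gamma_r^\sigma$ and $\theta\in\Theta_\sigma$ for some
$\sigma$, where
$$
\Theta_\sigma=\{\theta\in\Z^3:\ \sigma_\alpha\theta_\alpha\leq s\
\text{whenever}\ \sigma_\alpha\neq0\}.
$$
Put $P_\sigma=\sum\limits_{\theta\in\Theta_\sigma}\widehat
f(\theta)e^{i\theta\cdot x}$. We claim that
\begin{equation}\label{main}
\Bigl|S_n^{g_j}(x)-\sum_\sigma P_\sigma A_r^\sigma(Mx)\Bigr|\leq
Cn^{26}L^{-1}.
\end{equation}
Since $n<M_{j+2}/2$, (\ref{coef}) allows us to replace $g_j(k)$ in
$S_n^{g_j}(x)$ by $\widehat f(\theta)h(l)\Psi(l/L)$, with a total
error at most $2(2n+1)^3M_{j+2}^{-1}$. Next we replace $\Psi(l/L)$ by
$1$. As $\sum\limits_{|l|\leq r}|h(l)|\leq Cr^{24}$, (\ref{psi}) and
(\ref{tail}) bound the error by $CM^{1/2}r^{25}L^{-1}$. Finally we
drop the restriction $|\theta|<M/2$. By (\ref{tail}), this adds an
error at most $Cr^{24}M_{j+2}^{-2}$. The resulting expression is
$\sum P_\sigma A_r^\sigma(Mx)$. Since $M\leq n$, $r\leq n$ and
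$L\leq M_{j+2}$, (\ref{main}) follows.

It remains to estimate $P_\sigma A_r^\sigma(Mx)$ for each $\sigma$.
Assume first that $f$ vanishes on $Y_\sigma$. Write
$\theta=(\theta',\theta'')$ and $x=(x',x'')$, where one prime marks
the coordinates with $\sigma_\alpha\neq0$. The numbers
$\sum\limits_{\theta''}\widehat
f(\theta',\theta'')e^{i\theta''\cdot x''}$ are the Fourier
coefficients of the restriction of $f$ to $Y_\sigma$, so they are all
zero. The definition of $\Theta_\sigma$ restricts only $\theta'$, and
the series defining $P_\sigma$ converges absolutely. Hence
$P_\sigma=0$. For $\sigma=0$ this just says that $P_0=f(x)=0$.

Now assume that $f$ does not vanish identically on $Y_\sigma$. Since
$j$ is not exceptional, there is $y\in Y_\sigma$ with $f_j(y)\neq0$.
Then $H_L(My)\neq0$, and so $\text{\rm dist}(My,Z)\leq1/L$. The
polynomial $A_r^\sigma$ vanishes on $Z$ by Proposition~\ref{p1}, and
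its first derivatives are bounded by $Cr^{25}$. Hence
$|A_r^\sigma(My)|\leq Cr^{25}L^{-1}$. If $\sigma_\alpha\neq0$, then
all frequencies of $A_r^\sigma$ have the same $\alpha$-th coordinate,
so $|A_r^\sigma|$ does not depend on the $\alpha$-th variable. Thus
$|A_r^\sigma(Mx)|=|A_r^\sigma(My)|$. Since $|P_\sigma|\leq
M^{1/2}\leq n$, we get $|P_\sigma A_r^\sigma(Mx)|\leq Cn^{26}L^{-1}$.
The lemma now follows from (\ref{main}).
\end{proof}

To finish the proof of Theorem~\ref{t1}, put
$$
c(k,k')=\frac{g_0(k)g_1(k')}{g_0(0)g_1(0)}\ \ \text{for}\ \
(k,k')\in\Z^3\times\Z^3.
$$
Then $c(0)=1$, and $c(k,k')=O(|(k,k')|^{42})$ by (\ref{growth}).
Moreover,
$$
S_n^c(x,x')=\frac{S_n^{g_0}(x)\,S_n^{g_1}(x')}{g_0(0)g_1(0)}\ \
\text{for}\ \ x,x'\in\T^3.
$$
Fix $x$ and $x'$. For large $n$ define $j=j(n)$ by
$20M_j\leq n<20M_{j+1}$. Then $j(n)\to\infty$. For all sufficiently
large $n$, Lemma~\ref{l2} bounds the factor corresponding to the
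parity of $j$ by $Cn^{26}L_j^{-1}$. By (\ref{growth}), the other
factor is bounded by $Cn^{24}$. Since $n\leq M_{j+1}^2$, (\ref{par})
gives $L_j\geq n^{j/200}$. Hence
$$
|S_n^c(x,x')|\leq Cn^{50-j(n)/200}\ \ \text{for all sufficiently
large $n$.}
$$
Thus $c\in\NN_6$, and Theorem~\ref{t1} is proved.

\section{Proof of Theorem~\ref{t2}}

We translate the series by a vector depending quadratically on new
variables. The gradient of this vector is small, so the cubic partial
sums hardly feel the new frequencies. Its second derivatives make the
coefficients decay.

\begin{lemma}\label{l3} Let $q,m\in\N$, $m\geq q$ and $A\geq0$.
Assume that $c\in\NN_q$ and $c(k)=O(|k|^A)$. Then there exists
$\widetilde c\in\NN_{q+m}$ such that
$\widetilde c(k)=O\bigl(|k|^{A-(m-q+1)/2}\bigr)$.
\end{lemma}

\begin{proof} Pick a smooth function $\chi:\R^m\to[0,\infty)$
supported on $\{|z|\leq1/(4q)\}$ with $\int\chi=(2\pi)^m$. Define
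$\Phi:\R^m\to\R^q$ by
$$
\Phi_\alpha(z)=\sum_{j=1}^{m-\alpha+1}z_jz_{j+\alpha-1}\ \
\text{for}\ \ 1\leq\alpha\leq q.
$$
For $k\in\Z^q$ let $u_k(z)=\chi(z)e^{ik\cdot\Phi(z)}$. Identifying
$\T^m$ with $[-\pi,\pi)^m$, we regard $u_k$ as a smooth function on
$\T^m$. Put $p=m-q+1$. We shall verify, by standard arguments for
oscillatory integrals, that
\begin{align}
|\widehat u_k(l)|&\leq C_N|l|^{-N}&&\text{for $N\in\N$,
$|l|\geq|k|$, $l\neq0$,}\label{far}
\\
|\widehat u_k(l)|&\leq C|k|^{-p/2}&&\text{for $k\neq0$ and all
$l\in\Z^m$,}\label{near}
\end{align}
with constants independent of $k$ and $l$.

Since $|\partial_j\Phi_\alpha(z)|\leq2|z|$, we have
$|\partial_j(k\cdot\Phi)|\leq|k|/2$ on the support of $\chi$. Let
$|l|\geq|k|$, $l\neq0$, and choose $j$ with $|l_j|=|l|$. On the
support of $\chi$ the phase $\phi(z)=(k\cdot\Phi(z)-l\cdot z)/|l|$
satisfies $|\partial_j\phi|\geq1/2$, and all its derivatives are
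bounded uniformly in $k$ and $l$. Integrating $\int\chi
e^{i|l|\phi}$ by parts $N$ times in $z_j$, we obtain (\ref{far}).

For $k\in\R^q\setminus\{0\}$ write
$k\cdot\Phi(z)=\frac12Q_kz\cdot z$, where $Q_k$ is a real symmetric
matrix depending linearly on $k$. Its entry in position $(j,j')$
equals $2k_1$ if $j=j'$, equals $k_{|j-j'|+1}$ if $0<|j-j'|<q$, and
is zero otherwise. Let $\alpha$ be the largest index with
$k_\alpha\neq0$. The submatrix with rows $1,\dots,m-\alpha+1$ and
columns $\alpha,\dots,m$ is triangular with non-zero diagonal. Hence
$Q_k$ has rank at least $p$. The $p$-th largest singular value of
$Q_k$ is therefore a positive continuous function on the compact set
$\{|k|=1\}$. So there is $\epsilon>0$ such that each $Q_k$ has at
least $p$ eigenvalues of modulus at least $\epsilon|k|$, counted with
multiplicity.

Writing $|\widehat u_k(l)|^2$ as a double integral in the variables
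$z+y$ and $z$, we get
$$
|\widehat u_k(l)|^2\leq\int_{\R^m}\biggl|\int_{\R^m}
\chi(z+y)\chi(z)e^{iQ_ky\cdot z}\,dz\biggr|\,dy\leq
C\int_{|y|\leq1}\frac{dy}{(1+\|Q_ky\|_2)^{m+1}},
$$
where $\|\cdot\|_2$ is the Euclidean norm. The second inequality
holds because the functions $z\mapsto\chi(z+y)\chi(z)$ vanish for
$|y|>1$, have a common compact support, and have derivatives of each
order bounded uniformly in $y$. In an orthonormal basis of
eigenvectors of $Q_k$ we have $\|Q_ky\|_2\geq\epsilon|k|\,\|y'\|_2$,
where $y'\in\R^p$ consists of $p$ of the coordinates of $y$. The
other coordinates range over a bounded set. Thus the last integral is
at most $C|k|^{-p}$, which proves (\ref{near}).

Now put
$$
\widetilde c(k,l)=c(k)\,\widehat u_k(l)\ \ \text{for}\ \
(k,l)\in\Z^q\times\Z^m.
$$
Then $\widetilde c(0)=1$. Using (\ref{near}) for $|l|<|k|$ and
(\ref{far}) for $|l|\geq|k|$, we see that
$\widetilde c(k,l)=O(|(k,l)|^{A-p/2})$. Each $u_k$ is the sum of its
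absolutely convergent Fourier series. Hence for $x\in\T^q$ and
$z\in[-\pi,\pi)^m$,
$$
S_n^{\widetilde c}(x,z)=\chi(z)\,S_n^c(x+\Phi(z))-
\sum_{|k|\leq n}\,\sum_{|l|>n}c(k)\widehat u_k(l)
e^{i(k\cdot x+l\cdot z)}.
$$
By (\ref{far}), the double sum is $O(n^{A+q+m-N})$ for each $N>m$.
The point $x+\Phi(z)$ does not depend on $n$ and $c\in\NN_q$, so the
first term also tends to zero faster than any power of $1/n$. Thus
$\widetilde c\in\NN_{q+m}$.
\end{proof}

Let $d\geq96$. Apply Lemma~\ref{l3} with $q=6$, $m=d-6$ and $A=42$ to
the element of $\NN_6$ given by Theorem~\ref{t1}. We obtain an
element of $\NN_d$ with coefficients $O(|k|^s)$, where
$$
s=42-\frac{d-11}2=\frac{95-d}2<0.
$$
Theorem~\ref{t2} is proved.

\begin{remark}\label{last}\rm Lemma~\ref{l3} does not depend on the
way the initial series was built. Any $c\in\NN_q$ with
$c(k)=O(|k|^A)$, $A\geq0$, yields elements of $\NN_d$ with
coefficients tending to zero for all $d>2A+2q-1$. Thus any reduction
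of the dimension or of the exponent in Theorem~\ref{t1} would lower
the dimension in Theorem~\ref{t2}.
\end{remark}

\end{document}
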